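# Pseudo-Anosov monodromy and the second stage of the solvable filtration

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is not known whether the solvable filtration of Cochran, Orr and Teichner separates topological concordance classes. We show that, on a natural class of hyperbolic fibered knots, one of its first terms already determines the knot type. A knot belongs to this class if its dilatation is, up to sign, a root of a symmetric irreducible factor of its Alexander polynomial. A connected sum of such knots is $(2.5)$-solvable only if its summands cancel in pairs. For irreducible Alexander polynomials of degree at least four, the level $(1.5)$ determines the zero surgery. The proof uses no signatures. It evaluates the second moment of the intersection pairing on a nilpotent cover of the fiber.

**Contents**

1. Introduction
2. Lagrangians in nilpotent covers of the fiber
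3. Flat systems and their correspondences
4. The second moment of the intersection pairing
5. Cancellation of solvable sums

References

## 1. Introduction

Let $\mathcal C$ be the topological concordance group of oriented knots in $S^3$. The inverse of a knot $K$ is its reversed mirror image $-K$. Cochran, Orr and Teichner [COT] filtered $\mathcal C$ by the subgroups $\mathcal F_{(h)}$ of $(h)$-solvable knots. A knot lies in $\mathcal F_{(h)}$ if it bounds a grope or a Whitney tower of height $h+2$ in the $4$-ball. We ask when such an object of finite height forces the existence of a disk.

The monodromy of a hyperbolic fibered knot is pseudo-Anosov, with some dilatation $\lambda>1$. We call the knot **reciprocal** if $\lambda$ or $-\lambda$ is a root of a symmetric irreducible factor of its Alexander polynomial. The figure-eight knot is reciprocal. So is every hyperbolic knot obtained by plumbing positive Hopf bands along a tree (Example 5.5).

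**Theorem 5.1.** *Let $K_1,\dots,K_m$ be reciprocal knots. Then $K_1\#\cdots\#K_m$ is $(2.5)$-solvable if and only if its summands can be arranged in pairs of the form $J,-J$.*

Thus such a sum is a ribbon knot as soon as it bounds a grope or a Whitney tower of height $4.5$. Two reciprocal knots that agree in $\mathcal C/\mathcal F_{(2.5)}$ are isotopic.

**Corollary 5.2.** *The subgroup of $\mathcal C$ generated by reciprocal knots meets $\mathcal F_{(2.5)}$ trivially. It is a direct sum of cyclic groups, with one $\mathbb Z$ for each pair $\{K,-K\}$ of distinct reciprocal knots and one $\mathbb Z/2$ for each reciprocal knot with $K=-K$.*

Much of this is already visible at the level $(1.5)$, which governs the Casson–Gordon invariants [COT, Theorem 9.11].

**Theorem 5.4.** *Let $K$ and $J$ be reciprocal knots of genus at least two with irreducible Alexander polynomials. If $K\#-J$ is $(1.5)$-solvable, then the zero surgeries on $K$ and $J$ are homeomorphic, preserving orientation.*

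### 1.1. Some history

The filtration does not terminate. The quotient $\mathcal F_{(n)}/\mathcal F_{(n.5)}$ was shown to be nonzero for $n=2$ in [COT] and for all $n$ by Cochran and Teichner [CT]. Cochran, Harvey and Leidy proved that it has infinite rank [CHL]. These results concern knots built so that a suitable $L^2$-signature is nonzero. Casson–Gordon invariants also distinguish particular families of closely related knots, such as the mutants of Kirk and Livingston [KL].

Cancellation theorems are classical under a ribbon hypothesis. Casson and Gordon proved that the closed monodromy of a fibered homotopy ribbon knot extends over a handlebody [CG]. Miyazaki deduced that suitable ribbon sums of fibered knots cancel in pairs [Mi]. Baker concluded that the slice–ribbon conjecture implies that concordant tight fibered knots are isotopic [Ba]. For recent work in this direction see [AR].

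Those arguments require an actual disk whose group is a quotient of the knot group. The point of Theorem 5.1 is that an approximation of one fixed height suffices, whatever the genus and the number of summands, and with no condition on the fundamental group.

### 1.2. Lagrangians, flat surfaces and a second moment

A $(2.5)$-solution determines a nilpotent cover $S$ of the fiber. It also provides a nonzero cycle $c$ on $S$ with $\gamma c\cdot c=0$ for every lift $\gamma$ of every power of the monodromy. For reciprocal knots the invariant foliations are defined by closed $1$-forms $dx$ and $dy$, and both become exact on $S$. So $S$ develops into the plane.

We sum $(\gamma c\cdot c)^2$ over the lifts of a high power of the monodromy. After normalization, this sum is a matrix coefficient of the monodromy acting on $L^2$ of the fiber product $S\times_{\mathbb R^2}S$, taken modulo the deck group. Only components of finite area contribute in the limit, and these turn out to be graphs of conjugacies between monodromies. The limit is positive unless one of the conjugacies reverses orientation.

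The algebra in Section 2 comes from [COT]. Lemma 4.4 is Hopf's argument for mixing, in the form given by Coudène [Co]. Proposition 3.3 is related to Möller's theorem that a translation surface which does not cover a torus has a unique primitive quotient [Mö].

### 1.3. What is left open

We do not decide whether $\bigcap_h\mathcal F_{(h)}$ is trivial. The announced failure of disk embedding for free groups [O] gives reason to doubt it; we make no use of that work. Our method says nothing about monodromies with nonorientable foliations. Some hypothesis is necessary, since $8_{20}$ is a hyperbolic fibered ribbon knot.

### 1.4. Outline and conventions

Section 2 extracts a Lagrangian from a solution. Sections 3 and 4 concern only surfaces. Section 5 proves the theorems and gives examples.

We use the following standard facts [BB, Lemma 4.3], [Mc, Theorem 5.3]. The eigenvalues of a pseudo-Anosov map on $H_1$ have modulus at most $\lambda$, and this bound is attained exactly when the invariant foliations are orientable. In that case exactly one eigenvalue has modulus $\lambda$, counting multiplicity, and it is $\mu=\pm\lambda$. The closed-up fiber is then a translation surface on which the map is affine, with derivative $\operatorname{diag}(\mu,\mu^{-1})$. There are no horizontal or vertical saddle connections or closed leaves.

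Modules are left modules. Regular covers may be disconnected.

## 2. Lagrangians in nilpotent covers of the fiber

Let $K_1,\dots,K_m$ be reciprocal knots, and let $M$ be the zero surgery on their sum. Then $M$ fibers over the circle with fiber
$$\Sigma=F_0\cup F_1\cup\dots\cup F_m.$$
Here $F_i$ is the fiber of $K_i$ for $i\ge1$, and $F_0$ is a sphere with $m$ holes on which the monodromy is the identity.

Let $W$ be an $(n.5)$-solution for $M$, where $n=1$ or $2$. Let $\pi'$ be the commutator subgroup of $\pi_1W$, and let $t$ be a meridian. The vector space $B=H_1(\pi';\mathbb Q)$ is finite dimensional [COT, Proposition 2.11].

Let $\Lambda$ be either trivial or the largest torsion-free nilpotent quotient of $\pi'$ of class at most $n$. Then $\Gamma=\Lambda\rtimes\langle t\rangle$ is a quotient of $\pi_1W$. It is poly-torsion-free-abelian, and $\Gamma^{(n+1)}=1$. Write $\mathbb K$ and $\mathcal K$ for the quotient skew fields of $\mathbb Q\Lambda$ and $\mathbb Q\Gamma$. The ring $\mathcal R=\mathbb K[t^{\pm1}]$ is a principal ideal domain, $H_*(M;\mathcal K)=0$, and $H_1(M;\mathcal R)$ carries a nonsingular linking form $B\ell$ with values in $\mathcal K/\mathcal R$ [COT, §§2–3].

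The $\Gamma$-cover of $M$ is $\Sigma_\Lambda\times\mathbb R$, so $H_1(M;\mathcal R)=H_1(\Sigma;\mathbb K)$. This space also carries the nonsingular intersection form
$$\langle c,c'\rangle=\sum_{g\in\Lambda}(c\cdot gc')\,g.$$

**Lemma 2.1.** *A submodule $P\subset H_1(M;\mathcal R)$ that equals its annihilator under $B\ell$ is a Lagrangian for $\langle\ ,\ \rangle$.*

*Proof.* By [COT, Lemma 2.14], $P$ is the $\mathcal K/\mathcal R$-dual of $H_1(M;\mathcal R)/P$. Duality preserves dimension over $\mathbb K$, as one checks on cyclic modules. So $P$ has half the total dimension.

Choose a $\mathbb K$-basis of $P$ consisting of cycles in $\Sigma_\Lambda$. Let $c,c'$ be two of them, placed at heights $\frac12$ and $0$. Up to sign and conjugation, $B\ell(c,c')$ is represented by the equivariant intersection number of $c'$ with any $2$-chain over $\mathcal K$ bounded by $c$.

Embed $\mathcal K$ in the skew field of Laurent series $\mathbb K((t))$. Since $H_2(M;\mathbb K((t)))=0$, we may use a chain over this larger field instead. The chain $c\times[\frac12,\infty)$ gives the value
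$$\pm\sum_{k\ge1}\langle c,t^kc'\rangle\,t^k.$$
This lies in $\mathcal R$, so its coefficients vanish for large $k$. Hence $\langle P,t^kP\rangle=0$ for some $k$. Finally, $t^kP=P$. ∎

**Lemma 2.2.** *There is a submodule $P$ as in Lemma 2.1.*

*Proof.* By the proof of [COT, Theorem 4.2], the nonsingular intersection form $X\cdot X'$ on $H_2(W;\mathcal K)=H_2(W,M;\mathcal K)$ has a Lagrangian. Let $Q$ be its preimage in $H_2(W,M;\mathcal R)$, and put $P=\partial Q$. Since
$$B\ell(\partial X,\partial X')\equiv\pm X\cdot X'\pmod{\mathcal R},$$
the module $P$ annihilates itself.

Conversely, suppose that $z$ annihilates $P$. The torsion submodule of $H_2(W,M;\mathcal R)$ lies in $Q$. It is dual to the torsion module $H_1(W;\mathcal R)$, compatibly with $B\ell$; see the proof of [COT, Theorem 4.4]. So $z$ dies in $H_1(W;\mathcal R)$, and $z=\partial X$ for some $X$.

Intersection with $X$ maps $Q$ into $\mathcal R$. The quotient by $Q$ is finitely generated and torsion-free, so $Q$ is a direct summand. By Poincaré duality and universal coefficients, some $X_0\in H_2(W;\mathcal R)$ has the same intersections with $Q$ as $X$ does. Then $X-X_0\in Q$, and therefore $z\in P$. ∎

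For $i\ge1$, let $\iota_i:H_1(F_i;\mathbb Q)\to B$ be induced by inclusion. Let $v_i^\pm\in H_1(F_i;\mathbb R)$ be eigenvectors for the simple eigenvalues $\mu_i^{\pm1}$, where $|\mu_i|$ is the dilatation of $K_i$.

**Lemma 2.3.**

(a) *The kernel of $\iota_i$ is isotropic, and $\iota_i(v_i^\pm)\neq0$.*

(b) *If $n=2$, the longitude $\partial F_i$ is nontrivial in the largest torsion-free nilpotent quotient of $\pi'$ of class two.*

*Proof.* Isotropy follows from [COT, Theorem 4.4] and Lemma 2.1, both with $\Lambda$ trivial. The kernel is rational and $t$-invariant, and $\mu_i$ is Galois conjugate to $\mu_i^{-1}$. So if $\iota_i$ killed one of $v_i^\pm$, it would kill both. This is impossible because $v_i^+\cdot v_i^-\ne0$.

For (b), let $\widetilde W$ be the infinite cyclic cover of $W$, and let $E$ be the image of
$$H_2(\widetilde W;\mathbb Q)\longrightarrow H_2(\pi'/\pi'';\mathbb Q)=\textstyle\bigwedge^2B.$$
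By the five-term exact sequence, the second lower central quotient of $\pi'$ is rationally $\bigwedge^2B/E$.

The Wang sequence embeds $H_2(\widetilde W;\mathbb Q)/(t-1)$ in $H_2(W;\mathbb Q)$. The latter is spanned by classes from the cover with group $\pi''$, and these map to zero in $\bigwedge^2B$. Hence $t-1$ is surjective on $E$. Since $E$ is finite dimensional, it contains no nonzero invariant vector.

The longitude maps to $\sum_j\iota_i(a_j)\wedge\iota_i(b_j)$, where $a_j,b_j$ is a symplectic basis of $H_1(F_i)$. This vector is invariant. Its component in the product of the generalized eigenspaces for $\mu_i$ and $\mu_i^{-1}$ is a nonzero multiple of $\iota_i(v_i^+)\wedge\iota_i(v_i^-)$. So it does not lie in $E$. ∎

## 3. Flat systems and their correspondences

**Definition 3.1.** A *flat system* of dilatation $\lambda>1$ consists of the following data, with $i$ ranging over a finite set.

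1. A countable torsion-free nilpotent group $\Lambda$ and a semidirect product $\Lambda\rtimes\langle t\rangle$. We put $s=t^2$ and $\kappa=\lambda^2$.

2. Closed connected oriented surfaces $\hat F_i$, each with a translation structure $\omega_i$ and an affine homeomorphism $\psi_i$ of derivative $\pm\operatorname{diag}(\lambda,\lambda^{-1})$. Either every $F_i$ is $\hat F_i$ minus a fixed point of $\psi_i$ (the *punctured case*), or every $F_i$ equals $\hat F_i$ (the *closed case*).

3. Regular $\Lambda$-covers $S_i\to F_i$ on which the action extends to $\Lambda\rtimes\langle t\rangle$, with $t$ covering $\psi_i$. We put $S=\bigsqcup S_i$.

4. A map $D=(x,y):S\to\mathbb R^2$ such that $dx+\sqrt{-1}\,dy$ is the pullback of $\omega_i$ on $S_i$. It is equivariant for an action on the plane in which $\Lambda$ acts by translations and $s$ acts by $\operatorname{diag}(\kappa,\kappa^{-1})$.

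The covers define maps $\iota_i:H_1(\hat F_i;\mathbb Q)\to H_1(\Lambda;\mathbb Q)$ with $\iota_i\psi_{i*}=t\iota_i$. We require their kernels to be isotropic. In the punctured case, we require the loop around each puncture to be nontrivial in $\Lambda$. In the closed case, we require each $\iota_i$ to be injective and each genus to be at least two.

Put $\epsilon=\epsilon_i=\pm1$ on $S_i$, according as $dx\wedge dy$ agrees with the given orientation or not. Intersection numbers are taken with the given orientations. Complex structures are those defined by the $\omega_i$.

The metric completion $\bar S$ adds cone points of infinite angle, which we again call punctures. Their links are lines, so $H_1(S)=H_1(\bar S)$. The *singular points* are the punctures and the finite cone points, and $S^\circ$ denotes their complement.

We will count translates by means of the following observation, which holds for any regular cover of a surface with a flat or Riemannian metric.

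**Lemma 3.2.** *For every compact $Z\subset S$ there is a constant $C$ such that a path of length $\ell$ meets $gZ$ for at most $C(1+\ell)$ elements $g\in\Lambda$.*

*Proof.* Some closed $r$-neighborhood $Z'$ of $Z$ is compact, and each point lies in boundedly many translates of $Z'$. If the path meets $gZ$, then $gZ'$ contains a point of a fixed $r$-net along the path. ∎

Now put
$$\widetilde Y=\{(p,p')\in S^\circ\times S^\circ: D(p)=D(p')\},\qquad Y=\widetilde Y/\Lambda.$$
The space $Y$ is a flat surface with countably many components, and $s$ acts on it preserving area.

A *matching* is a $\Lambda$-equivariant homeomorphism $T:S_i\to S_j$ with $DT=D$. It is determined by the image of one nonsingular point. Its graph gives a component of $Y$ whose area equals that of $F_i$.

**Proposition 3.3.** *Every component of $Y$ of finite area comes from a matching. Every matching covers a homeomorphism $h:F_i\to F_j$ with $h\psi_i=\psi_jh$.*

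*Proof.* Let $Y_0$ be a component of finite area, lying over $F_i\times F_j$.

*Step 1: compactification.* Distinct singular points of $\bar S$ are a definite distance apart. So over any sufficiently small disk $\Delta\subset\mathbb R^2$, each component $N$ of $D^{-1}(\Delta)\subset\bar S$ contains at most one singular point. If $N$ contains no puncture, it is a finite branched cover of $\Delta$. Otherwise $N^\circ$ is the universal cover of $\Delta$ minus a point.

Cover $\hat F_i$ by finitely many small round disks $U$, each the quotient of such an $N$ by its stabilizer. The part of $Y$ over $U$ is a disjoint union of *pieces*. Each piece is the image of a component of $N^\circ\times_\Delta N'^\circ$, for some component $N'$ of $D^{-1}(\Delta)$. Every piece covers almost all of $U$, so only finitely many lie in $Y_0$.

Suppose that one of $N,N'$ has a puncture over a point $w$ and the other does not. Near $w$, each component of $N^\circ\times_\Delta N'^\circ$ then contains a spiral of infinite area on which one coordinate stays in a compact subset of $S$. The map from this spiral to $Y$ has bounded multiplicity. So the piece has infinite area and does not lie in $Y_0$.

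Two cases remain. If neither $N$ nor $N'$ has a puncture, the piece is a finite branched cover of $U$ with finitely many points removed. If both have punctures over the same point, the piece is a cover of the punctured disk $U$, of finite degree when its area is finite.

Adding finitely many points to $Y_0$ therefore gives a closed Riemann surface $X$ with branched covers
$$f:X\to\hat F_i,\qquad f':X\to\hat F_j.$$
They satisfy $f^*\omega_i=f'^*\omega_j$, and the two punctures, if present, have the same preimage. Moreover $\iota_if_*=\iota_jf'_*$, because $S_i$ and $S_j$ pull back to the same cover of $Y_0$.

*Step 2: a common quotient.* For a real functional $\theta$ on $H_1(\Lambda;\mathbb Q)$, let $\eta_i^\theta$ be the holomorphic form on $\hat F_i$ whose real part represents $\theta\iota_i$. Then $f^*\eta_i^\theta=f'^*\eta_j^\theta$.

We claim that the fields $f^*\mathbb C(\hat F_i)$ and $f'^*\mathbb C(\hat F_j)$ share a nonconstant function $u$. In the closed case, take the ratio of two independent forms $\eta_i^\theta$.

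In the punctured case, let $z$ denote the local primitive of $\omega_i$ or $\omega_j$ that vanishes at the puncture. Given a polynomial $p$, ask for a meromorphic function that is holomorphic away from the puncture and has the same principal part there as $p(1/z)$. This imposes finitely many linear conditions on $p$. Choose a nonzero $p$ without constant term that satisfies the conditions on both surfaces. The two functions pull back to functions on $X$ with the same principal parts, so they differ by a constant. This proves the claim.

The intersection of the two fields is thus the function field of a closed Riemann surface $X_0$. Let $q:\hat F_i\to X_0$ be the corresponding map. The function $\eta_i^\theta/du$ lies in both fields, so $\eta_i^\theta$ descends to a holomorphic form on $X_0$. Hence $\ker q_*\subset\ker\iota_i$ on rational homology.

Now $\ker q_*$ is symplectic, being the orthogonal complement of the image of the transfer, while $\ker\iota_i$ is isotropic. So $\ker q_*=0$, and $\hat F_i$ and $X_0$ have the same genus. By Riemann–Hurwitz, $q$ has degree one if this genus is at least two. In genus one we are in the punctured case, $q$ is unbranched, and the pole of $u$ has a single preimage. Again the degree is one.

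The same holds for $\hat F_j$. So $f'=hf$ for an isomorphism $h$ of translation surfaces that preserves the punctures.

*Step 3: the matching.* Consider the pairs $(p,p')\in S_i^\circ\times S_j^\circ$ whose images correspond under $h$. Modulo $\Lambda$ they form a covering space of the nonsingular part of $F_i$. The difference $D(p)-D(p')$ is locally constant on it, so $Y_0$ is one of its components. The degree of $Y_0$ is finite.

Consequently the holonomies of $S_i$ and $h^*S_j$, based at a pair representing a point of $Y_0$, agree on a subgroup of finite index. Roots are unique in a torsion-free nilpotent group, so the holonomies are equal. Thus $h$ lifts to a matching whose graph gives $Y_0$.

*Step 4: the monodromies.* If $h$ is covered by a matching, then $\iota_jh_*=\iota_i$. So $\sigma=\psi_j^{-1}h\psi_ih^{-1}$ satisfies $\iota_j\sigma_*=\iota_j$. Its derivative is $\pm1$, so it is holomorphic. It fixes the puncture, or else the genus is at least two, so it has finite order.

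The image of $\sigma_*-1$ is therefore symplectic. It is also isotropic, so $\sigma_*=1$. A holomorphic automorphism that is trivial on homology is the identity in genus at least two, and also in genus one if it has a fixed point. Hence $\sigma$ is the identity. ∎

## 4. The second moment of the intersection pairing

Fix a flat system. By Lemma 3.2, a given cycle $c$ meets $\gamma c$ for $O(\kappa^k)$ elements $\gamma\in\Lambda s^k$. We show that the intersection numbers can vanish for almost all of them only for a geometric reason.

**Theorem 4.1.** *Suppose that a nonzero class $c\in H_1(S;\mathbb Q)$ satisfies*
$$\#\{\gamma\in\Lambda s^k:\gamma c\cdot c\ne0\}=o(\kappa^k)\qquad(k\to\infty).\tag{4.1}$$
*Then there is a matching $S_i\to S_j$ with $\epsilon_i\neq\epsilon_j$.*

A nonsingular vertical leaf is mapped isometrically onto a line by $D$, so it is properly embedded. Let $V_c(p)$ be the number of times that $c$ crosses the vertical leaf through $p$, counted positively in the direction of increasing $x$. Define $H_c(p)$ similarly, using the horizontal leaf and increasing $y$. Both functions are defined almost everywhere and depend linearly on the class $c$.

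Represent $c$ by horizontal and vertical segments in $S^\circ$. The images under $\Lambda\rtimes\langle s\rangle$ of their endpoints and of all singular points form a countable set. Choose $x_0$ and $y_0$ different from all coordinates of points in this set.

**Lemma 4.2.** *In $\bar S$, the class $c$ is represented by $a+a'$, where $a$ is a finite horizontal chain in $\{y=y_0\}$ with coefficient function $V_c$, and $a'$ is a finite vertical chain. It is also represented by $b+b'$, where $b$ is a finite vertical chain in $\{x=x_0\}$ with coefficient function $H_c$, and $b'$ is a finite horizontal chain. For any class, the vanishing of $a$ or of $b$ implies that the class is zero.*

*Proof.* Slide each horizontal segment vertically to the level $y_0$. It meets finitely many singular points on the way and is cut at each of them. The endpoints sweep out $a'$. A vertical leaf meets $\{y=y_0\}$ exactly once, so the coefficient function of $a$ is $V_c$.

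If $a=0$, the class is represented by a vertical cycle. Such a cycle vanishes, since there are no vertical closed leaves or saddle connections. The argument for $b$ is the same. ∎

Choose $\delta>0$ so small that the segments of $a$ thicken to closed nonsingular rectangles with $y_0\le y\le y_0+\delta$, and those of $b$ to closed nonsingular rectangles with $x_0\le x\le x_0+\delta$. Put
$$\alpha=V_c\cdot 1_{\{y_0\le y\le y_0+\delta\}},\qquad \beta=H_c\cdot1_{\{x_0\le x\le x_0+\delta\}}.$$
Almost everywhere, these are finite linear combinations of the indicator functions of the rectangles. Define functions on $Y$ by
$$\varphi(p,p')=\sum_{g\in\Lambda}\alpha(gp)\alpha(gp'),\qquad \varphi'(p,p')=\epsilon(p)\epsilon(p')\sum_{g\in\Lambda}\beta(gp)\beta(gp').$$
They are bounded and compactly supported. Let $U$ be the unitary operator $\chi\mapsto\chi\circ s^{-1}$ on $L^2(Y)$.

**Lemma 4.3.** *If (4.1) holds, then $(U^k\varphi,\varphi')\to0$.*

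*Proof.* We first show that $\gamma a\cdot b\neq0$ for only $o(\kappa^k)$ elements $\gamma\in\Lambda s^k$. By the choice of $x_0$ and $y_0$, the chain $\gamma a$ misses $b'$, and $\gamma a'$ misses $b$. So $\gamma a\cdot b=\gamma c\cdot c$ unless $\gamma a'$ meets $b'$.

Suppose that $\gamma a'$ meets $b'$. Then $\gamma$ moves one of the finitely many $x$-coordinates of $a'$ to within a bounded distance of $x_0$. Every point of $a\cap\gamma^{-1}b$ then has $x$-coordinate within $O(\kappa^{-k})$ of that one. The map $s^k$ carries these parts of $a$ to boundedly many segments of bounded length. By Lemma 3.2, only boundedly many such $\gamma$ have $\gamma a\cap b\ne\emptyset$. This proves the assertion.

For $w\in\mathbb R^2$, put
$$I_\gamma(w)=\sum_{D(p)=w}\epsilon(p)\,\alpha(\gamma^{-1}p)\,\beta(p).$$
Expanding the square and unfolding the integral over $Y$ gives
$$(U^k\varphi,\varphi')=\sum_{\gamma\in\Lambda s^k}\int_{\mathbb R^2}I_\gamma^2.$$
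The map $D$ is injective on each rectangle, so the functions $I_\gamma$ are uniformly bounded. Each is supported in a plane rectangle of area $\delta^2\kappa^{-k}$.

Let $R$ be a rectangle of $\alpha$ and $R'$ one of $\beta$. Each $\Lambda$-orbit meets a fixed compact set boundedly often. So for only boundedly many $\gamma\in\Lambda s^k$ does one of $\gamma R$ and $R'$ contain a corner of the other. For all other $\gamma$, and for $k$ large, $\gamma R$ either misses $R'$ or crosses it completely from left to right.

Apart from boundedly many exceptions, $I_\gamma$ is therefore equal to $\gamma a\cdot b$ throughout its plane rectangle. So the sum has $o(\kappa^k)$ nonzero terms, each of size $O(\kappa^{-k})$. ∎

Call a matching *periodic* if it commutes with a positive power of $s$. The periodic matchings form a groupoid $\mathcal G$.

**Lemma 4.4.** *As $k\to\infty$ through the factorials, $(U^k\varphi,\varphi')$ tends to the finite sum*
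$$\sum_{(T:S_i\to S_j)\in\mathcal G}\frac{\epsilon_i\epsilon_j}{\operatorname{area}F_i}\int_{S_i}\alpha(p)\alpha(Tp)\,dp\int_{S_i}\beta(q)\beta(Tq)\,dq.\tag{4.2}$$

*Proof.* Let $\mathcal N\subset L^2(Y)$ be the closed subspace of those $\chi$ for which $U^k\chi\to0$ weakly as $k\to+\infty$. Testing against the vectors $U^j\chi$ shows that this condition is equivalent to $(U^k\chi,\chi)\to0$. It is therefore also equivalent to $U^{-k}\chi\to0$ weakly.

The horizontal and vertical flows on $Y$ are defined almost everywhere and preserve area. They give strongly continuous unitary groups $u_\tau$ and $v_\tau$, with
$$U^kv_\tau=v_{\tau/\kappa^k}U^k,\qquad U^{-k}u_\tau=u_{\tau/\kappa^k}U^{-k}.$$
For any $\chi$ and $\chi'$,
$$\big(U^k(v_\tau\chi-\chi),\chi'\big)=\big(U^k\chi,\;v_{-\tau/\kappa^k}\chi'-\chi'\big)\longrightarrow0.$$
So $v_\tau\chi-\chi\in\mathcal N$. Using $U^{-k}$ gives $u_\tau\chi-\chi\in\mathcal N$ as well.

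Hence $\mathcal N$ contains the orthogonal complement of the functions invariant under both flows. Those functions are locally constant, so they are supported on components of finite area. We may thus replace $\varphi$ by its averages over these components, of which only finitely many meet its support.

A component that is not periodic under $s$ eventually misses the support of $\varphi'$. A periodic one is preserved by $s^k$ when $k$ is a large factorial. By Proposition 3.3, the periodic components of finite area correspond to the elements of $\mathcal G$. Integrating $\varphi$ and $\varphi'$ over them gives (4.2). ∎

*Proof of Theorem 4.1.* Suppose that every matching preserves $\epsilon$. By Lemmas 4.3 and 4.4, the sum (4.2) is zero. We show that each connected component of the groupoid $\mathcal G$ contributes a nonnegative amount to it.

Fix an index $i$. Let $\mathcal G_i$ be the set of periodic matchings with source $S_i$, and let $Z$ be the group of those that also have target $S_i$. This group acts freely on $S_i^\circ$ and preserves the local homeomorphism $D$, so it has a measurable fundamental domain. For $p,q\in S_i^\circ$, put
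$$J(p,q)=\sum_{T\in\mathcal G_i}\alpha(Tp)\beta(Tq).$$
The sum is finite, because the points $Tq$ are distinct and lie in one fiber of $D$.

The assignment $(T_1,T_2)\mapsto T_2T_1^{-1}$ identifies $(\mathcal G_i\times\mathcal G_i)/Z$ with the set of arrows in the component of $i$. So that component contributes
$$\frac1{\operatorname{area}F_i}\int_{(S_i^\circ\times S_i^\circ)/Z}J^2$$
to (4.2). It follows that $J=0$ almost everywhere, for every $i$.

Choose $i$ so that $c$ has nonzero part in $S_i$. By Lemma 4.2, $\beta$ is not almost everywhere zero on $S_i$. Pick a point $q$ with $\beta(q)\ne0$ and with $J(\,\cdot\,,q)=0$ almost everywhere. Consider the class
$$e=\sum_{T\in\mathcal G_i}\beta(Tq)\,T^{-1}c\ \in H_1(S_i;\mathbb Q),$$
where $T^{-1}$ is applied to the part of $c$ in the target of $T$. On the strip $y_0\le y\le y_0+\delta$ we have $V_e=J(\,\cdot\,,q)=0$. So $e=0$ by Lemma 4.2. But
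$$H_e(q)=\sum_{T\in\mathcal G_i}\beta(Tq)^2>0,$$
a contradiction. ∎

## 5. Cancellation of solvable sums

**Theorem 5.1.** *A sum $K_1\#\cdots\#K_m$ of reciprocal knots is $(2.5)$-solvable if and only if its summands cancel in pairs.*

*Proof.* The knot $J\#-J$ is ribbon, and solvability is a concordance invariant. By induction, it suffices to find one cancelling pair in a nonempty $(2.5)$-solvable sum.

Use the notation of Section 2, with $n=2$ and with $\Lambda$ the quotient of class two. For $i\ge1$, regard $F_i$ as a punctured translation surface, and represent the monodromy by the pseudo-Anosov map $\psi_i$. This does not change its action on the homology of the $\Lambda$-cover. Let $\lambda$ be the largest of the dilatations, let $I$ be the set of indices that attain it, and put $s=t^2$ and $\kappa=\lambda^2$.

*The cycle.* By Lemma 2.3(b), each circle $\partial F_i$ is acyclic over $\mathbb K$. The Mayer–Vietoris sequence gives an orthogonal, $t$-invariant decomposition
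$$H_1(\Sigma;\mathbb K)=\bigoplus_{i=0}^mH_1(F_i;\mathbb K).$$
By Lemmas 2.1 and 2.2, this space has a $t$-invariant Lagrangian $P$. A summand with $i\in I$ is nonzero and nonsingular, so $P$ is not orthogonal to it. After clearing denominators, we obtain a cycle $c=\sum c_i$ in $P$, with $c_i$ in the cover of $F_i$, such that $c_I=\sum_{i\in I}c_i$ is not null-homologous.

For every $\gamma\in\Gamma$,
$$\sum_{i=0}^m\gamma c_i\cdot c_i=0.$$
If $i\notin I$, the length of $s^kc_i$ is $o(\kappa^k)$. By Lemma 3.2, the $i$-th term is then nonzero for only $o(\kappa^k)$ elements $\gamma\in\Lambda s^k$. So $c_I$ satisfies (4.1).

*Shrinking the deck group.* Let $B_1\subset B$ be spanned by the images of the $\iota_i$ with $i\in I$, together with the generalized eigenspaces of $t$ for roots of unity. Let $\Lambda_1$ be the preimage of $B_1$ in $\Lambda$, and let $S$ be the $\Lambda_1$-cover of $\bigsqcup_{i\in I}F_i$.

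The $\Lambda$-cover of this surface is a disjoint union of translates of $S$, indexed by $\Lambda/\Lambda_1\subset B/B_1$. The cycle $c_I$ meets finitely many of them. After translating $c$, we may assume that the part $c'$ of $c_I$ in $S$ itself is not null-homologous.

The action of $s$ on $B/B_1$ has no nonzero periodic vector. Hence, for large $k$ and all $\gamma\in\Lambda_1s^k$,
$$\gamma c_I\cdot c_I=\gamma c'\cdot c'.$$
So $c'$ satisfies (4.1) for the group $\Lambda_1$.

*The developing map.* The generalized $\kappa$-eigenspace of $s$ on $B_1\otimes\mathbb R$ is spanned by the eigenvectors $\iota_i(v_i^+)$, $i\in I$. These are nonzero by Lemma 2.3(a). So there is a functional $\xi$ on $B_1\otimes\mathbb R$ with $\xi s=\kappa\xi$ that is nonzero on all of them. Choose $\xi'$ in the same way for $\kappa^{-1}$ and the $v_i^-$.

The classes $\xi\iota_i$ and $\xi'\iota_i$ are nonzero multiples of the classes of the two closed forms that define the invariant foliations of $\psi_i$. Rescale these forms, allowing negative factors, so that they represent $\xi\iota_i$ and $\xi'\iota_i$. Let $D_i:\widetilde F_i\to\mathbb R^2$ be their primitive on the universal cover. The meridian acts on the plane by an affine map with a unique fixed point, which we take as the origin. Then
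$$D(g,p)=(\xi(g),\xi'(g))+D_i(p)$$
is well defined on $S_i=\Lambda_1\times_{\pi_1F_i}\widetilde F_i$, and it is equivariant for $\Lambda_1$ and $s$. By Lemma 2.3, these data form a punctured flat system.

*Conclusion.* Theorem 4.1 and Proposition 3.3 give indices with $\epsilon_i\ne\epsilon_j$, hence $i\neq j$, and an orientation-reversing homeomorphism $F_i\to F_j$ that conjugates $\psi_i$ to $\psi_j$. Its suspension is a homeomorphism of knot complements that reverses orientation and preserves the generator of $H_1$. By Gordon and Luecke [GL], it takes meridian to meridian. Therefore $K_j=-K_i$. ∎

**Corollary 5.2.** *The only relations among reciprocal knots, in $\mathcal C$ or in $\mathcal C/\mathcal F_{(2.5)}$, are the consequences of the relations $K+(-K)=0$.*

This is the statement given in the introduction. It follows from Theorem 5.1 because $-K$ is reciprocal whenever $K$ is. The next consequence allows the second knot to be any hyperbolic fibered knot.

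**Corollary 5.3.** *A reciprocal knot is the unique knot of least dilatation among the hyperbolic fibered knots in its class modulo $\mathcal F_{(2.5)}$.*

*Proof.* Let $K$ be reciprocal with dilatation $\lambda$, and let $J$ be a hyperbolic fibered knot in its class. The symmetric irreducible factor with root $\pm\lambda$ occurs exactly once in the Alexander polynomial of $K$. Since $K\#-J$ is algebraically slice, the Fox–Milnor condition shows that this factor divides the Alexander polynomial of $J$. So the dilatation of $J$ is at least $\lambda$. If it equals $\lambda$, then $J$ is reciprocal, and $J=K$ by Theorem 5.1. ∎

**Theorem 5.4.** *Let $K$ and $J$ be reciprocal knots of genus at least two with irreducible Alexander polynomials. If $K\#-J$ is $(1.5)$-solvable, then their zero surgeries are homeomorphic, preserving orientation.*

*Proof.* Take $K_1=K$, $K_2=-J$ and $n=1$ in Section 2, with $\Lambda$ the torsion-free abelianization of $\pi'$. The kernel of each $\iota_i$ is a proper invariant subspace by Lemma 2.3(a), so it is zero by irreducibility.

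The curve separating $F_1$ from $F_2$ now lifts to the $\Lambda$-cover. Its lifts span a $t$-invariant isotropic line $N\subset H_1(\Sigma;\mathbb K)$. The Mayer–Vietoris sequence identifies
$$N^\perp/N=H_1(\hat F_1;\mathbb K)\oplus H_1(\hat F_2;\mathbb K),$$
and both summands are nonzero because the genera are at least two. If $P$ is the Lagrangian given by Lemmas 2.1 and 2.2, the image of $P\cap N^\perp$ is a $t$-invariant Lagrangian in this sum.

From this Lagrangian, construct the cycle, the smaller deck group and the developing map exactly as in the proof of Theorem 5.1. The result is a closed flat system with a nonzero class satisfying (4.1). Theorem 4.1 and Proposition 3.3 give an orientation-reversing conjugacy between the closed monodromies of $K$ and $-J$. Their mapping tori are the zero surgeries on $K$ and $-J$, and the latter is the zero surgery on $J$ with its orientation reversed. ∎

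**Example 5.5.** Plumb positive Hopf bands along a planar tree, and suppose that the boundary is a hyperbolic knot. A'Campo's hyperbolic slalom knots [A] are of this kind. Let $\theta$ be the largest eigenvalue of the adjacency matrix of the tree. The monodromy is a product of two multitwists, and Thurston's construction [T] gives
$$\lambda+\lambda^{-1}=\theta^2-2.$$
The core curves can be oriented so that all crossings between the two multicurves have the same sign. So the foliations are orientable, and $\lambda$ or $-\lambda$ is a root of the Alexander polynomial.

The intersection form of the fiber is unimodular and the tree is bipartite, so the adjacency matrix has determinant $\pm1$. Thus $\theta$ is a totally real unit greater than one, and it has a conjugate of modulus less than one. The corresponding conjugates of $\lambda$ lie on the unit circle, so the minimal polynomial of $\lambda$ is symmetric. Hence the knot is reciprocal.

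Different planar embeddings of one tree give the same Seifert form. By Theorem 5.1, two of the resulting knots agree modulo $\mathcal F_{(2.5)}$ only when they are isotopic.
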